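\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\tbif}{T_{\mathrm{bif}}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}{Theorem}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem*{question}{Question}

\numberwithin{equation}{section}

\title[Lyapunov exponents and discrete representations]{Lyapunov exponents, discrete representations and bifurcation currents}
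\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Lyapunov exponent of a random walk on a finitely generated group as a function of a representation into $\PSL_2(\CC)$. Deroin and Dujardin proved that the $dd^c$ of this function is supported exactly on the bifurcation locus. We show that neither this current nor any of its exterior powers gives mass to the discrete representations, and that the mass near the discrete faithful ones decays faster than any power of the distance. We also show that the exponent and the stationary measure have Taylor expansions of all orders at every discrete faithful representation, with no assumption on its geometry.

We then specialize to projective structures on a compact Riemann surface. Their degree vanishes to infinite order along the Bers boundary, and this boundary is a null set for the bifurcation measure.
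\end{abstract}

\maketitle

\section{Introduction}

The Lyapunov exponent of a random product of matrices is the exponential growth rate of its norm. When the matrices depend holomorphically on a parameter, the exponent is a plurisubharmonic function, and its failure to be pluriharmonic measures the instability of the dynamics.

This principle was first exploited for rational maps. DeMarco \cite{demarco} showed that the $dd^c$ of the Lyapunov exponent is a positive current whose support is the bifurcation locus. In that setting stable maps are dense, so the whole current lives on the boundary of the stability locus. For quadratic polynomials it is the harmonic measure of the Mandelbrot set. In \cite{dd1}, Deroin and Dujardin built the corresponding current $\tbif$ for representations of a finitely generated group into $\PSL_2(\CC)$, and proved that its support is again the bifurcation locus. By work of Sullivan \cite{sullivan}, this locus is the complement of the interior of the set of discrete faithful representations. It therefore consists of two very different parts. One is the boundary of that set, which contains the cusped and degenerate Kleinian groups of the family. The other is the open set of representations that are not discrete or not faithful. Later, in \cite{dd2} and \cite{dd3}, the same authors compared the space of projective structures on a Riemann surface with the space of polynomials, the Bers slice playing the role of the connectedness locus. They proved that the Bers boundary lies in the support of the top exterior power of $\tbif$.

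These results concern supports, and they leave open whether the current charges the boundary of the stability locus, as it does for rational maps. To our knowledge this had not been decided, even for Bers slices. The problem is tied to the regularity of the exponent. By Le Page \cite{lepage} the exponent is H\"older continuous, and by Ruelle \cite{ruelle} it is analytic under uniform hyperbolicity. Without uniform hyperbolicity, Bezerra and Duarte \cite{bezerraduarte} bounded its local H\"older exponent from above for random products in $\SL_2(\RR)$.

In this paper we solve the problem for every finitely generated group. We work with a holomorphic family of non-elementary representations and a generating random walk with an exponential moment, and we call such data an admissible family (Definition \ref{def:admissible}). We denote by $\DF$ the set of discrete faithful parameters, we measure distances with any Hermitian metric, and we set
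\[\varepsilon_c(r):=\exp\big(-c\,(\log(1/r))^{5/4}\big),\qquad c>0,\quad 0<r<1.\]
This function tends to zero faster than any power of $r$. Our first main result is Theorem \ref{thm:mass}.

\begin{theorem}
Let $(\rho_\lambda)_{\lambda\in\Lambda}$ be an admissible family and let $1\leq p\leq\dim\Lambda$. Then $\tbif^p$ gives no mass to the set of parameters for which $\rho_\lambda$ has discrete image.

Moreover, for every compact set $K\subset\DF$ there are $c,C>0$ such that, for small $r$, the mass of $\tbif^p$ in the $r$-neighborhood of $K$ is at most $C\varepsilon_c(r)$.
\end{theorem}

So the situation is opposite to the one for rational maps: the boundary of the stability locus belongs to the support but carries nothing. The rapid decay resembles the Lifshitz tails of the density of states at the spectral edges of a random Schr\"odinger operator (see \cite{pasturfigotin}).

The second main result, Theorem \ref{thm:smooth}, is about the regularity of the Lyapunov exponent $\chi(\lambda)$ and of the stationary measure $\nu_\lambda$ on the Riemann sphere.

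\begin{theorem}
In an admissible family with $\DF\neq\emptyset$, let $u$ be either the function $\chi$ or the function $\lambda\mapsto\int f\,d\nu_\lambda$, where $f\in C^\infty(\PP^1)$. There is $F\in C^\infty(\Lambda)$ such that, for every $N$ and locally uniformly in $\lambda$,
\[u(\lambda)=F(\lambda)+O\big(\dist(\lambda,\DF)^N\big).\]
In particular $u$ has a Taylor expansion of every order at each point of $\DF$, and all its derivatives extend continuously from the interior of $\DF$ to the closure of this interior.
\end{theorem}

For instance, the drift of a simple random walk on a quasi-Fuchsian group is smooth up to the boundary of quasi-Fuchsian space, degenerate groups of unbounded geometry included.

In Theorem \ref{thm:bers} we apply these results to projective structures. The degree of such a structure is the asymptotic covering rate of its developing map.

\begin{theorem}
Let $X$ be a compact Riemann surface of genus $g\geq 2$ and let $B(X)$ be the Bers slice in the space of projective structures on $X$. There are $c,C>0$ such that
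\[\deg(\sigma)\leq C\varepsilon_c\big(\dist(\sigma,B(X))\big)\]
for every $\sigma\notin\overline{B(X)}$ close to $B(X)$. The bifurcation measure $\tbif^{3g-3}$ gives no mass to $\partial B(X)$.
\end{theorem}

The proofs do not use the classification of Kleinian groups. Discreteness enters through a counting argument, which shows that the hyperbolic image of a geodesic word of length $n$ backtracks by at most $O(n^{4/5})$. It follows that words of length $n$ hardly change when the parameter moves by $\exp(-Cn^{4/5})$. On the other hand, such words determine the exponent up to an error $e^{-cn}$. The gap between these two scales gives all three theorems.

\subsection{Structure of the paper}

In Section \ref{sec:setup} we define admissible families and collect the facts we need about discrete groups and random products.

In Section \ref{sec:words} we bound the cancellation in geodesic words, and we deduce a perturbation estimate for long words.

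In Section \ref{sec:mass} we approximate the exponent by pluriharmonic functions near $\DF$ and estimate the mass of the bifurcation currents.

In Section \ref{sec:smooth} we obtain the Taylor expansions, and in Section \ref{sec:proj} we treat projective structures.

Section \ref{sec:questions} contains two questions that our method does not answer.

\section{Lyapunov exponents for holomorphic families of representations}
\label{sec:setup}

In this section we fix the setting and recall the bifurcation current. We then put some classical estimates in the locally uniform form needed later.

\subsection{Admissible families and bifurcation currents}

Let $G$ be a group with a finite symmetric generating set $S$ and word length $|\cdot|$. For a complex $2\times2$ matrix we write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the norm of the Hermitian product $\langle M,N\rangle=\tr(MN^*)$. Both norms make sense on $\PSL_2(\CC)$. If $o\in\HH^3$ is the point fixed by $\PSU(2)$, then
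\begin{equation}
\label{eq:norm}
d(o,Ao)=2\log\|A\|,\qquad \|A^{-1}\|=\|A\|\geq1,\qquad A\in\PSL_2(\CC).
\end{equation}

\begin{defn}
\label{def:admissible}
An \emph{admissible family} consists of a connected complex manifold $\Lambda$, of non-elementary representations $\rho_\lambda:G\to\PSL_2(\CC)$ depending holomorphically on $\lambda\in\Lambda$, and of a probability measure $\mu$ on $G$. We require that the support of $\mu$ generates $G$ as a semigroup and that $\sum_{g}e^{s|g|}\mu(g)<\infty$ for some $s>0$.
\end{defn}

From now on an admissible family is fixed and $m=\dim\Lambda$. We denote by $w_k$ a random element with law $\mu^{*k}$. The Lyapunov exponent is
\[\chi(\lambda)=\lim_{k\to\infty}\frac1k\,\EE\log\|\rho_\lambda(w_k)\|.\]
By theorems of Furstenberg, $\chi(\lambda)>0$, there is a unique $\mu$-stationary probability measure $\nu_\lambda$ on $\PP^1$, and
\begin{equation}
\label{eq:furstenberg}
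\frac1k\,\EE\log\|\rho_\lambda(w_k)v\|\longrightarrow\chi(\lambda)\quad\text{uniformly over unit vectors }v\in\CC^2
\end{equation}
(see \cite{bougerollacroix} and \cite{dd1}). The function $\chi$ is continuous and plurisubharmonic \cite{dd1}, and the \emph{bifurcation current} is $\tbif=dd^c\chi$. Since the potential is continuous, the exterior powers $\tbif^p$ are well defined and give no mass to proper analytic subsets \cite{bedfordtaylor}.

The following theorem gives the context for our results. It is not used in their proofs.

\begin{thm}[\cite{sullivan}, \cite{dd1}]
\label{thm:support}
Assume that some $\rho_\lambda$ is faithful and that the $\rho_\lambda$ are not all conjugate. Then the support of $\tbif$ is the complement of the interior of $\DF$.
\end{thm}

The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Discrete faithful parameters}

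The next lemma is a standard consequence of J{\o}rgensen's inequality \cite{jorgensen}. This inequality states that
\[|\tr^2A-4|+|\tr[A,B]-2|\geq1\]
whenever $A$ and $B$ generate a discrete non-elementary group.

\begin{lem}
\label{lem:packing}
The set $\DF$ is closed. For every compact set $K\subset\DF$ there is $C>0$ such that
\[\#\{\gamma\in G\colon d(o,\rho_\lambda(\gamma)o)\leq R\}\leq Ce^{2R},\qquad\lambda\in K,\quad R\geq0.\]
\end{lem}

\begin{proof}
Let $\Lambda'\subset\Lambda$ be compact. We claim that there is an open neighborhood $V$ of the identity such that $\rho_\lambda(\gamma)\notin V$ for all $\gamma\neq1$ and $\lambda\in\Lambda'\cap\DF$.

Otherwise there are $\lambda_j\to\lambda$, with $\lambda_j\in\DF$, and $\gamma_j\neq1$ such that $A_j=\rho_{\lambda_j}(\gamma_j)$ tends to the identity. Choose $h_1,h_2\in G$ whose images under $\rho_\lambda$ are loxodromic with no common fixed point. For large $j$, J{\o}rgensen's inequality shows that the discrete group generated by $A_j$ and $\rho_{\lambda_j}(h_i)$ is elementary. Hence $A_j$ preserves the pair of fixed points of the loxodromic element $\rho_{\lambda_j}(h_i)$. Being close to the identity, it fixes both points. So $A_j$ has four fixed points and is trivial, which contradicts faithfulness.

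The condition $\rho_\lambda(\gamma)\notin V$ passes to limits, so $\DF$ is closed. For the second statement take $\Lambda'=K$ and a compact neighborhood $W$ of the identity with $WW^{-1}\subset V$. The sets $\rho_\lambda(\gamma)W$ are pairwise disjoint. Those that we are counting lie in $\{A\colon d(o,Ao)\leq R+C\}$, whose Haar measure is $O(e^{2R})$.
\end{proof}

\subsection{Random products in the projective space of matrices}

We start from the contraction estimate that underlies the work of Le Page (see \cite{lepage} and \cite[Ch.~V]{bougerollacroix}).

\begin{lem}
\label{lem:contraction}
For every compact set $\Lambda'\subset\Lambda$ there are $\alpha\in(0,1]$ and $c,C>0$ such that
\[\EE\|\rho_\lambda(w_k)v\|^{-\alpha}+\EE\|\rho_\lambda(w_k)^*v\|^{-\alpha}\leq Ce^{-ck}\]
for all $\lambda\in\Lambda'$, all $k\geq0$ and all unit vectors $v$.
\end{lem}

\begin{proof}
Fix $\lambda$. By \eqref{eq:furstenberg} there is $k_0$ such that $t=\log\|\rho_\lambda(w_{k_0})v\|$ has expectation at least $1$ for every unit vector $v$. We have $|t|\leq C|w_{k_0}|$ and $e^{-\alpha t}\leq1-\alpha t+\alpha^2t^2e^{\alpha|t|}$. The exponential moment then gives $\EE e^{-\alpha t}\leq1-\alpha/2$ for small $\alpha$.

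This expectation is continuous in $(\lambda,v)$ by dominated convergence, so it is at most $1-\alpha/4$ for all nearby parameters. Iterating over independent blocks of $k_0$ steps bounds the first term near $\lambda$. We conclude by compactness, since Jensen's inequality allows us to decrease $\alpha$ at the cost of decreasing $c$.

For $A\in\SL_2(\CC)$ we have $\|A^*v\|=\|A^{-1}v'\|$, where $v'$ is a unit vector orthogonal to $v$. So the second term is the first term for the measure $g\mapsto\mu(g^{-1})$.
\end{proof}

Let $\PP^3$ be the projective space of $2\times2$ matrices. On $\PP^1$ and $\PP^3$ we use the Fubini--Study distance, denoted by $\angle$. Thus
\[\cos\angle(M,N)=\frac{|\langle M,N\rangle|}{\|M\|_2\|N\|_2}.\]
The matrices of rank one form a compact submanifold of $\PP^3$, the image of the embedding $([x],[y])\mapsto[xy^*]$ of $\PP^1\times\PP^1$. For $f\in C^\infty(\PP^1)$ we can therefore fix $\tilde f\in C^\infty(\PP^3)$ with $\tilde f([xy^*])=f([x])$.

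Given $k\geq1$, let $a,g,b$ be independent random elements with laws
\begin{equation}
\label{eq:coupling}
a\sim\mu^{*\lfloor k/2\rfloor},\qquad g\sim\mu,\qquad b\sim\mu^{*\lceil k/2\rceil}.
\end{equation}
Then $ab$ has law $\mu^{*k}$ and $agb$ has law $\mu^{*(k+1)}$.

\begin{lem}
\label{lem:coupling}
Let $\Lambda'\subset\Lambda$ be compact and let $f\in C^\infty(\PP^1)$. There are $c,C>0$ such that, for all $\lambda\in\Lambda'$ and $k\geq1$, the following quantities are at most $Ce^{-ck}$:
\begin{enumerate}[(i)]
\item $\EE\,\angle\big(\rho_\lambda(ab),\rho_\lambda(agb)\big)$;
\item $\big|\chi(\lambda)-\EE\big(\log\|\rho_\lambda(agb)\|_2-\log\|\rho_\lambda(ab)\|_2\big)\big|$;
\item $\big|\int f\,d\nu_\lambda-\EE\tilde f([\rho_\lambda(ab)])\big|$.
\end{enumerate}
\end{lem}

\begin{proof}
We drop $\lambda$ from the notation. For unit vectors $v,v'$ and $A\in\SL_2(\CC)$ we have $\sin\angle(Av,Av')\leq\|Av\|^{-1}\|Av'\|^{-1}$. We raise this to the power $\alpha/2$ and apply the Cauchy--Schwarz inequality and Lemma \ref{lem:contraction}. Since angles are bounded, we get
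\begin{equation}
\label{eq:directions}
\EE\,\angle\big(\rho(w_k)v,\rho(w_k)v'\big)+\EE\,\angle\big(\rho(w_k)^*v,\rho(w_k)^*v'\big)\leq Ce^{-ck}.
\end{equation}

Fix a unit vector $e$ and put $Q(M)=(Me)(M^*e)^*$ for $M\in\SL_2(\CC)$. Write the singular value decomposition as $M=txy^*+t^{-1}x'y'^*$, where $t=\|M\|$. Then
\[\sin\angle(M,xy^*)\leq t^{-2},\qquad\sin\angle(Me,x)\leq\|Me\|^{-2},\qquad\sin\angle(M^*e,y)\leq\|M^*e\|^{-2}.\]
Hence $\angle(M,Q(M))\leq C(\|Me\|^{-\alpha}+\|M^*e\|^{-\alpha})$, and so
\begin{equation}
\label{eq:rankone}
\EE\,\angle\big(\rho(w_k),Q(\rho(w_k))\big)\leq Ce^{-ck}.
\end{equation}

The vectors $\rho(ab)e$ and $\rho(agb)e$ are the images under $\rho(a)$ of two vectors independent of $a$. Likewise, $\rho(ab)^*e$ and $\rho(agb)^*e$ are the images under $\rho(b)^*$ of two vectors independent of $b$. By \eqref{eq:directions}, the expected angle between $Q(\rho(ab))$ and $Q(\rho(agb))$ is exponentially small. Together with \eqref{eq:rankone} this proves (i).

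By \eqref{eq:rankone}, $\EE\tilde f([\rho(ab)])$ is exponentially close to $\EE f([\rho(w_k)e])$. By \eqref{eq:directions}, the latter is exponentially close to $\int\EE f(\rho(w_k)z)\,d\nu(z)$, which equals $\int f\,d\nu$ by stationarity. This proves (iii).

For (ii), let $u_k=\EE\log\|\rho(w_{k+1})\|_2-\EE\log\|\rho(w_k)\|_2$, which is the expectation in the statement. Then $u_k=\EE\varphi([\rho(w_k)])$, where
\[\varphi([M])=\sum_{h\in G}\mu(h)\log\frac{\|\rho(h)M\|_2}{\|M\|_2}.\]
As a function on $\PP^3$, the logarithm is bounded in absolute value by $\log\|\rho(h)\|$ and is $\|\rho(h)\|^2$-Lipschitz. Its $\theta$-H\"older constant is thus at most $(2\log\|\rho(h)\|)^{1-\theta}\|\rho(h)\|^{2\theta}$. For small $\theta$ this is $\mu$-summable, uniformly on $\Lambda'$. So $\varphi$ is uniformly $\theta$-H\"older, and (i) gives
\[|u_{k+1}-u_k|\leq\EE\big|\varphi([\rho(agb)])-\varphi([\rho(ab)])\big|\leq Ce^{-ck}.\]
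Hence $u_k$ converges exponentially fast. Its Ces\`aro means tend to $\chi$, so the limit is $\chi$.
\end{proof}

\section{Geodesic words in Kleinian groups}
\label{sec:words}

In this section we prove the deterministic estimates on which the paper rests. The orbit map of a Kleinian group need not be a quasi-isometric embedding, so a geodesic word can give a product of matrices with a lot of cancellation. We show that the logarithmic loss at any single cut is nevertheless sublinear in the length.

\subsection{Sublinear cancellation}

\begin{thm}
\label{thm:cancellation}
Let $K\subset\DF$ be compact. There is $C_0>0$ such that, for all $\lambda\in K$ and all $\gamma',\gamma''\in G$ with $|\gamma'\gamma''|=|\gamma'|+|\gamma''|=n$,
\[\|\rho_\lambda(\gamma')\|\,\|\rho_\lambda(\gamma'')\|\leq\exp(C_0n^{4/5})\,\|\rho_\lambda(\gamma'\gamma'')\|.\]
\end{thm}

The proof starts like the usual proof of the Morse lemma, with the exponential contraction of the projection to a geodesic. The quasi-geodesic hypothesis of that lemma is replaced by Lemma \ref{lem:packing}.

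\begin{proof}
Choose a geodesic $1=\gamma_0,\gamma_1,\dots,\gamma_n=\gamma'\gamma''$ in the Cayley graph with $\gamma_l=\gamma'$, where $l=|\gamma'|$. Put $x_i=\rho_\lambda(\gamma_i)o$. There is $L\geq1$, depending only on $K$, such that $d(x_i,x_{i+1})\leq L$. By \eqref{eq:norm} we have to prove that the Gromov product
\[D=\tfrac12\big(d(x_l,x_0)+d(x_l,x_n)-d(x_0,x_n)\big)\]
is at most $C_0n^{4/5}$. We may assume $D>0$. Notice that $D\leq Ln$.

Let $\sigma_-$ and $\sigma_+$ be the complete unit speed geodesics that are at $x_l$ at time zero and later pass through $x_0$ and $x_n$ respectively. Since triangles in $\HH^3$ are thin, there is a universal $\delta$ with
\begin{equation}
\label{eq:thin}
d(\sigma_-(t),\sigma_+(t))\leq\delta,\qquad0\leq t\leq D.
\end{equation}
Define $R>0$ by $\cosh R=4Ln/D$.

Let $\pi:\HH^3\to\RR$ be the parameter of the nearest point on $\sigma_+$. At distance $u$ from $\sigma_+$, the differential of $\pi$ has norm $1/\cosh u$. Consider the piecewise geodesic path through $x_l,x_{l+1},\dots,x_n$, whose length is at most $Ln$. Along it $\pi$ goes from $0$ to $d(x_l,x_n)\geq D$. For $t\in[0,D]$ let $y_+(t)$ be the first point of the path at which $\pi=t$, and let $j(t)\geq l$ be the index of the last vertex met up to that point. The function $j$ is nondecreasing and $|\pi(x_{j(t)})-t|\leq L$. Therefore
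\begin{equation}
\label{eq:monotone}
t'>t+2L\quad\Longrightarrow\quad j(t')>j(t).
\end{equation}

The part of the path at distance more than $R$ from $\sigma_+$ projects to a set of measure at most $Ln/\cosh R=D/4$. For $t\in[0,D]$ outside this set, $y_+(t)$ is within distance $R$ of $\sigma_+(t)$, and so
\[d(x_{j(t)},\sigma_+(t))\leq R+L.\]
In the same way, the path through $x_l,x_{l-1},\dots,x_0$ gives a nonincreasing function $i(t)\leq l$ with $d(x_{i(t)},\sigma_-(t))\leq R+L$ outside a set of measure at most $D/4$.

Both estimates hold on a set $E\subset[0,D]$ of measure at least $D/2$. For $t\in E$ put
\[\eta(t)=\gamma_{i(t)}^{-1}\gamma_{j(t)}.\]
By \eqref{eq:thin} we have $d(o,\rho_\lambda(\eta(t))o)\leq2R+2L+\delta$.

Choose a maximal subset $E'\subset E$ whose points are more than $2L$ apart. The closed intervals of radius $2L$ around these points cover $E$, so $\#E'\geq D/(8L)$. Since the path $(\gamma_i)$ is a geodesic, $|\eta(t)|=j(t)-i(t)$. By \eqref{eq:monotone} this length is strictly increasing on $E'$. In particular the elements $\eta(t)$, for $t\in E'$, are pairwise distinct. Lemma \ref{lem:packing} and the inequality $e^R\leq8Ln/D$ now give
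\[\frac{D}{8L}\leq Ce^{4R}\leq C'\Big(\frac nD\Big)^4.\]
Hence $D^5=O(n^4)$, with a constant depending only on $K$.
\end{proof}

\subsection{Perturbation of long words}

Let $U\subset\Lambda$ be a coordinate ball. We use the Euclidean distance of the chart and write $B(\lambda_0,r)$ for its balls. Choose holomorphic lifts to $\SL_2(\CC)$ of the maps $\lambda\mapsto\rho_\lambda(s)$ on $U$, for $s\in S$. For each $\gamma\in G$ fix a geodesic word, and let $M_\lambda(\gamma)$ be the corresponding product of lifts. It is a holomorphic lift of $\rho_\lambda(\gamma)$.

Products with little cancellation are stable under perturbation. This is familiar from the avalanche principle of Goldstein and Schlag \cite{goldsteinschlag}. In our situation a direct expansion is enough.

\begin{prop}
\label{prop:perturbation}
Let $K\subset\DF\cap U$ be compact. There is $C_1>0$ with the following property. If $n\geq1$, $\lambda_0\in K$ and $|\lambda-\lambda_0|\leq\exp(-C_1n^{4/5})$, then $\lambda\in U$ and
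\[\|M_\lambda(\gamma)-M_{\lambda_0}(\gamma)\|_2\leq\tfrac14\|M_{\lambda_0}(\gamma)\|_2\qquad\text{for all }\gamma\text{ with }|\gamma|\leq n.\]
\end{prop}

\begin{proof}
For large $C_1$ the parameter $\lambda$ stays in a fixed compact ball of $U$. Put $r=|\lambda-\lambda_0|$ and $D=C_0n^{4/5}$. Let $s_1\cdots s_q$ be the chosen word for $\gamma$, so that $q\leq n$. Write the lifts of $\rho_{\lambda_0}(s_i)$ and $\rho_\lambda(s_i)$ as $A_i$ and $A_i+E_i$. Then $\|E_i\|\leq Cr$.

Subwords of a geodesic word are geodesic. So, if we cut $A_1\cdots A_q$ at $p$ places, $p$ applications of Theorem \ref{thm:cancellation} show that the product of the norms of the pieces is at most $e^{pD}\|A_1\cdots A_q\|$.

Now expand $(A_1+E_1)\cdots(A_q+E_q)$, and consider the term in which $E_i$ is chosen exactly for $i\in I$. Cut the word immediately before and after each position in $I$. Since $\|A_i\|\geq1$, the norm of this term is at most
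\[(Cr)^{\#I}e^{2D\#I}\|A_1\cdots A_q\|.\]
Summing over the nonempty sets $I$ we obtain
\[\|M_\lambda(\gamma)-M_{\lambda_0}(\gamma)\|\leq\big((1+Cre^{2D})^n-1\big)\|M_{\lambda_0}(\gamma)\|.\]
If $C_1$ is large, then $Cnre^{2D}\leq1/10$ for every $n\geq1$. The statement follows because $\|\cdot\|\leq\|\cdot\|_2\leq\sqrt2\|\cdot\|$ and $\sqrt2(e^{1/10}-1)<1/4$.
\end{proof}

\section{Bifurcation currents near discrete representations}
\label{sec:mass}

In this section we show that, on small balls around a discrete faithful parameter, the Lyapunov exponent is extremely close to a pluriharmonic function.

\begin{thm}
\label{thm:approx}
Let $U\subset\Lambda$ be a coordinate ball and let $K\subset\DF\cap U$ be compact. There are $c,C,r_0>0$ such that for all $\lambda_0\in K$ and $r\leq r_0$ there is a pluriharmonic function $h$ on $B(\lambda_0,r)$ with
\[\sup_{B(\lambda_0,r)}|\chi-h|\leq C\varepsilon_c(r).\]
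\end{thm}

We deduce the mass estimate first, and give the proof afterwards.

\subsection{Application to the mass of the currents}

\begin{thm}
\label{thm:mass}
Let $1\leq p\leq m$. For every compact set $K\subset\DF$ there are $c,C>0$ such that, for small $r$, the mass of $\tbif^p$ in the $r$-neighborhood of $K$ is at most $C\varepsilon_c(r)$. Moreover $\tbif^p$ gives no mass to the set of parameters for which $\rho_\lambda(G)$ is discrete.
\end{thm}

\begin{proof}
We may assume that $K$ lies in a coordinate ball. We use the Chern--Levine--Nirenberg inequality \cite[Ch.~III, \S3]{demailly} in its rescaled form. If $v$ is continuous and plurisubharmonic on a ball of radius $4r$ in $\CC^m$, then the mass of $(dd^cv)^p$ in the concentric ball of radius $2r$ is at most $Cr^{2m-2p}\sup|v|^p$.

The $r$-neighborhood of $K$ is covered by $O(r^{-2m})$ balls $B(\lambda_0,2r)$ with $\lambda_0\in K$. On $B(\lambda_0,4r)$ we take $v=\chi-h$, with $h$ given by Theorem \ref{thm:approx}. Then $dd^cv=\tbif$, so the total mass is at most $Cr^{-2p}\varepsilon_c(4r)^p$. After decreasing $c$, this is the first statement.

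The closed set $\DF$ is a countable union of compact sets, so it has zero mass. For the second statement we replace $G$ by its quotient by $\bigcap_\lambda\ker\rho_\lambda$, and $\mu$ by its image. The new family is admissible and has the same exponent. For each $\gamma\neq1$ the set $\{\lambda\colon\rho_\lambda(\gamma)=1\}$ is now a proper analytic subset, so it has zero mass. Every parameter with discrete image lies in one of these countably many sets or in the set $\DF$ of the new family.
\end{proof}

\subsection{Proof of Theorem \ref{thm:approx}}

We first discard the long words. Let $a,g,b$ be as in \eqref{eq:coupling} and put $Y=|a|+|g|+|b|$. With $Z=\sum_he^{s|h|}\mu(h)$ we have $\EE e^{sY}\leq Z^{k+1}$. We can therefore fix an integer $\kappa\geq1$ such that the event $\Omega_k=\{Y\leq\kappa k\}$ satisfies
\begin{equation}
\label{eq:truncation}
\EE\big[(1+Y)\mathbf 1_{\Omega_k^c}\big]\leq Ce^{-s\kappa k/2}\,\EE e^{sY}\leq Ce^{-k}.
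\end{equation}

Given a small $r$, let $k=k(r)$ be the largest integer such that
\begin{equation}
\label{eq:scale}
r\leq\exp\big(-C_1(\kappa k)^{4/5}\big),
\end{equation}
where $C_1$ is the constant of Proposition \ref{prop:perturbation}. Then $k\geq c(\log(1/r))^{5/4}$. So it is enough to approximate $\chi$ on $B(\lambda_0,r)$ up to $Ce^{-ck}$.

For $|\gamma|\leq\kappa k$ and $\lambda\in B(\lambda_0,r)$ set
\[\ell_\gamma(\lambda)=\frac{\langle M_\lambda(\gamma),M_{\lambda_0}(\gamma)\rangle}{\|M_{\lambda_0}(\gamma)\|_2},\qquad\theta_\gamma(\lambda)=\angle\big(\rho_\lambda(\gamma),\rho_{\lambda_0}(\gamma)\big).\]
By Proposition \ref{prop:perturbation} we have $|\ell_\gamma(\lambda)|\geq\frac34\|M_{\lambda_0}(\gamma)\|_2$ and $\|M_\lambda(\gamma)\|_2\leq\frac54\|M_{\lambda_0}(\gamma)\|_2$. Thus the holomorphic function $\ell_\gamma$ has no zeros, and
\begin{equation}
\label{eq:split}
\log\|\rho_\lambda(\gamma)\|_2=\log|\ell_\gamma(\lambda)|-\log\cos\theta_\gamma(\lambda),\qquad\cos\theta_\gamma(\lambda)\geq\tfrac35.
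\end{equation}

On $\Omega_k$ both $ab$ and $agb$ have length at most $\kappa k$. We define
\[h(\lambda)=\EE\Big[\big(\log|\ell_{agb}(\lambda)|-\log|\ell_{ab}(\lambda)|\big)\mathbf 1_{\Omega_k}\Big].\]
This is a finite linear combination of pluriharmonic functions.

It remains to compare $h$ with $\chi$. The numbers $\log\|\rho_\lambda(ab)\|_2$ and $\log\|\rho_\lambda(agb)\|_2$ lie between $0$ and $C(1+Y)$. Hence Lemma \ref{lem:coupling}(ii), together with \eqref{eq:truncation} and \eqref{eq:split}, gives
\[|\chi(\lambda)-h(\lambda)|\leq Ce^{-ck}+\tfrac53\,\EE\big|\theta_{agb}(\lambda)-\theta_{ab}(\lambda)\big|\mathbf 1_{\Omega_k}.\]
By the triangle inequality in $\PP^3$,
\[\big|\theta_{agb}(\lambda)-\theta_{ab}(\lambda)\big|\leq\angle\big(\rho_\lambda(agb),\rho_\lambda(ab)\big)+\angle\big(\rho_{\lambda_0}(agb),\rho_{\lambda_0}(ab)\big).\]
We apply Lemma \ref{lem:coupling}(i) at $\lambda$ and at $\lambda_0$, and find that the right hand side has expectation at most $Ce^{-ck}$. All the parameters involved lie in a fixed compact neighborhood of $K$, so the constants do not depend on $\lambda_0$, $\lambda$ or $r$. This proves the theorem. \qed

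\section{Taylor expansions at discrete faithful parameters}
\label{sec:smooth}

In this section we prove the regularity statement for the exponent and for the stationary measure. We use the classical principle, going back to Bernstein, that a function which is approximated fast enough by regular functions is itself regular.

\subsection{From approximation to smoothness}

\begin{lem}
\label{lem:whitney}
Let $K\subset\RR^d$ be compact and let $u$ be a function defined near $K$. Assume that for all $x\in K$ and $r\leq r_0$ there is a smooth function $h_{x,r}$ on $B(x,r)$ such that, on this ball,
\[|u-h_{x,r}|\leq C_Nr^N,\qquad|\partial^\beta h_{x,r}|\leq C_\beta r^{-|\beta|}\]
for every $N$ and every multi-index $\beta$, with constants independent of $x$ and $r$. Then there is $F\in C^\infty(\RR^d)$ such that $u-F=O(\dist(\cdot,K)^N)$ near $K$ for every $N$. Moreover
\[\partial^\beta F(x)=\lim_{j\to\infty}\partial^\beta h_{x,2^{-j}r_0}(x),\qquad x\in K.\]
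\end{lem}

\begin{proof}
All the estimates below are uniform in $x\in K$. Put $r_j=2^{-j}r_0$ and $h_j=h_{x,r_j}$. Rescale the difference $h_{j+1}-h_j$ from $B(x,r_{j+1})$ to the unit ball. The resulting function $v$ is $O(r_j^N)$ for every $N$, and each of its $C^l$ norms is bounded. The interpolation inequality $\|v\|_{C^l}\leq C_l\|v\|_{C^0}^{1/2}\|v\|_{C^{2l}}^{1/2}$ then gives
\[\sup_{B(x,r_{j+1})}|\partial^\beta(h_{j+1}-h_j)|=O(r_j^N)\qquad\text{for all }\beta\text{ and }N.\]
Summing over $j$, we see that $\partial^\beta h_j$ is bounded on $B(x,r_j)$ independently of $j$. We also see that $\partial^\beta h_j(x)$ converges to a number $J_\beta(x)$, with an error $O(r_j^N)$ for every $N$.

Let $P_x^N(y)=\sum_{|\beta|\leq N}J_\beta(x)(y-x)^\beta/\beta!$. For $r_{j+1}\leq|y-x|<r_j$, Taylor's formula for $h_j$ yields
\begin{equation}
\label{eq:taylor}
u(y)=P_x^N(y)+O(|y-x|^{N+1}).
\end{equation}
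This also holds for $y=x$, since $J_0(x)=u(x)$.

Let $x,x'\in K$ be at distance $t<r_0/2$. By \eqref{eq:taylor}, the polynomial $P_x^N-P_{x'}^N$ is $O(t^{N+1})$ on $B(x,t)$. All norms on the polynomials of degree at most $N$ are equivalent, so after rescaling we get
\[\big|J_\beta(x)-\partial^\beta P_{x'}^N(x)\big|=O(t^{N+1-|\beta|}),\qquad|\beta|\leq N.\]
These are the compatibility conditions of Whitney's extension theorem \cite{whitney}. The theorem provides $F\in C^\infty(\RR^d)$ with $\partial^\beta F=J_\beta$ on $K$ for all $\beta$. To conclude, compare \eqref{eq:taylor} with Taylor's formula for $F$ at a nearest point of $K$.
\end{proof}

\subsection{The exponent and the stationary measure}

\begin{thm}
\label{thm:smooth}
Assume $\DF\neq\emptyset$. Let $u=\chi$, or let $u(\lambda)=\int f\,d\nu_\lambda$ with $f\in C^\infty(\PP^1)$. There is $F\in C^\infty(\Lambda)$ such that $u-F=O(\dist(\cdot,\DF)^N)$ locally uniformly, for every $N$.
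\end{thm}

\begin{proof}
By a partition of unity, it suffices to check the assumptions of Lemma \ref{lem:whitney} for a compact set $K\subset\DF$ contained in a coordinate ball.

For $u=\chi$ we take the function $h$ of Theorem \ref{thm:approx} on $B(\lambda_0,2r)$. It is harmonic and uniformly bounded, so its derivatives satisfy the required estimates on $B(\lambda_0,r)$.

For the stationary measure we take $k=k(2r)$ as in \eqref{eq:scale} and set
\[h(\lambda)=\EE\big[\tilde f([\rho_\lambda(ab)])\,\mathbf 1_{\Omega_k}\big].\]
By Lemma \ref{lem:coupling}(iii) and \eqref{eq:truncation} we have $|u-h|\leq Ce^{-ck}$, which is $O(r^N)$ for every $N$. If $|\gamma|\leq\kappa k$, Proposition \ref{prop:perturbation} shows that the holomorphic map
\[\lambda\longmapsto M_\lambda(\gamma)/\|M_{\lambda_0}(\gamma)\|_2\]
sends $B(\lambda_0,2r)$ into the compact set $\{M\colon\frac34\leq\|M\|_2\leq\frac54\}$. By Cauchy's estimates, its derivatives of order $l$ are $O(r^{-l})$ on $B(\lambda_0,r)$. The function $M\mapsto\tilde f([M])$ is smooth near this compact set. The chain rule now gives $|\partial^\beta h|\leq C_\beta r^{-|\beta|}$ on $B(\lambda_0,r)$.
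\end{proof}

On the interior of $\DF$ we have $u=F$, so all derivatives of $u$ extend continuously to the closure of this interior. Smoothness cannot be improved to analyticity.

\begin{cor}
The Taylor polynomials of $\chi$ at a point of $\DF$, in any holomorphic chart, are pluriharmonic. Under the assumptions of Theorem \ref{thm:support}, the Taylor series at a boundary point of $\DF$ does not converge to $\chi$ on any neighborhood of this point.
\end{cor}

\begin{proof}
By the last statement of Lemma \ref{lem:whitney}, the Taylor polynomials are limits of Taylor polynomials of pluriharmonic functions. If the series converged to $\chi$ near a boundary point, then $\tbif$ would vanish near this point. This contradicts Theorem \ref{thm:support}.
\end{proof}

\begin{rem}
Theorem \ref{thm:smooth} compares an arbitrary parameter with a discrete faithful one. It does not assert regularity on a whole neighborhood of a boundary point, so it is consistent with the obstructions of \cite{bezerraduarte}.
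\end{rem}

\section{The degree of projective structures near the Bers slice}
\label{sec:proj}

In this section we specialize to holonomies of projective structures. Let $X$ be a compact Riemann surface of genus $g\geq2$, with its metric of curvature $-1$. Let $P(X)\cong\CC^{3g-3}$ be the space of projective structures on $X$, and let $B(X)\subset P(X)$ be the Bers slice. If we normalize the developing maps at a base point, the holonomies form a holomorphic family of non-elementary representations of $\pi_1(X)$. The set $\overline{B(X)}$ is compact and contained in $\DF$.

The degree of $\sigma\in P(X)$ is
\[\deg(\sigma)=\operatorname{vol}(X)\lim_{R\to\infty}\frac{\#\big(\mathrm{dev}_\sigma^{-1}(z)\cap D_R\big)}{\operatorname{vol}(D_R)},\]
where $\mathrm{dev}_\sigma$ is the developing map, $D_R$ is a disc of radius $R$ in the universal cover, and $z\in\PP^1$ is arbitrary. Let $\chi_X(\sigma)$ be the Lyapunov exponent of the holonomy along Brownian motion on $X$. The natural bifurcation current of $P(X)$ is $\tbif=dd^c\chi_X$. We need the following results of Deroin and Dujardin.

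\begin{thm}[\cite{dd2}, \cite{dd3}]
\label{thm:dd}
The limit defining the degree exists, and $\chi_X$ is continuous. Moreover:
\begin{enumerate}[(i)]
\item there is a measure $\mu$ on $\pi_1(X)$ as in Definition \ref{def:admissible} such that $dd^c\chi_X$ is a positive multiple of the bifurcation current of $\mu$;
\item $\chi_X=\frac12+\frac{\deg}{2g-2}$, and the degree vanishes on $\overline{B(X)}$;
\item $\partial B(X)$ is contained in the support of $\tbif^{3g-3}$.
\end{enumerate}
\end{thm}

In \cite{dd2} the exponential moment in (i) is expressed with the hyperbolic displacement. Since $X$ is compact, this is comparable to the word length.

\begin{thm}
\label{thm:bers}
There are $c,C>0$ such that $\deg(\sigma)\leq C\varepsilon_c(\dist(\sigma,B(X)))$ for all $\sigma\notin\overline{B(X)}$ close to $B(X)$. For $1\leq p\leq3g-3$, the current $\tbif^p$ gives no mass to the projective structures with discrete holonomy, and in particular to $\partial B(X)$.
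\end{thm}

\begin{proof}
The second statement follows from Theorem \ref{thm:dd}(i) and Theorem \ref{thm:mass}.

By Theorem \ref{thm:dd}, the degree differs from a positive multiple of the exponent of $\mu$ by a pluriharmonic function. So Theorem \ref{thm:approx} applies to the degree as well. Let $\sigma_0\in\overline{B(X)}$ be a nearest point to $\sigma$ and put $r=|\sigma-\sigma_0|$. There is a pluriharmonic function $h$ on $B(\sigma_0,2r)$ with
\[|\deg-h|\leq\epsilon:=C\varepsilon_c(2r).\]
The degree is nonnegative and vanishes at $\sigma_0$. Hence $h+\epsilon$ is a nonnegative harmonic function whose value at $\sigma_0$ is at most $2\epsilon$. Harnack's inequality gives
\[\deg(\sigma)\leq h(\sigma)+\epsilon\leq C\epsilon,\]
and the first statement follows after decreasing $c$.
\end{proof}

\begin{rem}
For polynomials the bifurcation measure is carried by the boundary of the connectedness locus. In $P(X)$, on the contrary, every neighborhood of a point of $\partial B(X)$ has positive bifurcation measure by Theorem \ref{thm:dd}(iii), but this measure is singular with respect to every measure carried by $\partial B(X)$.
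\end{rem}

\section{Open questions about the rate of decay}
\label{sec:questions}

We do not know whether the exponent $5/4$ is optimal. It is the reciprocal of the exponent $4/5$ in Theorem \ref{thm:cancellation}, which comes from volume packing alone. If the factor $\exp(C_0n^{4/5})$ in that theorem could be replaced by a power of $n$, the proof of Theorem \ref{thm:approx} would give an error $C\exp(-r^{-c})$, which is the usual shape of a Lifshitz tail. The powers of a parabolic element show that a power of $n$ is the best one can hope for.

\begin{question}
Does Theorem \ref{thm:cancellation} hold with a factor $Cn^C$, uniformly on compact subsets of $\DF$?
\end{question}

Our results cover all finitely supported generating random walks on punctured surface groups. They do not cover Brownian motion on a punctured surface, because its discretization has an exponential moment for the hyperbolic displacement but not for the word length.

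\begin{question}
Does Theorem \ref{thm:bers} hold for parabolic projective structures on a punctured Riemann surface?
\end{question}

\end{document}
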